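\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{fact}[definition]{Fact}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}

\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\diam}{\mathrm{diam}}

\title{The Diameter of the Giant Component in\\ Percolated Power-Law Small-World Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Add to an $n$-cycle random edges whose probabilities decay as the power
$-\alpha$ of their length, and then keep every edge with probability $p$. For
$1<\alpha<2$ and $p$ close enough to $1$, Becchetti, Clementi, Pasquale,
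Trevisan and Ziccardi found $\Omega(n)$ nodes within polylogarithmic distance of
each other. We determine the diameter of the whole giant component, for every
$p$ above the critical probability. With probability tending to $1$, it equals
\[
L(\log n)+O\big((\log n)^{\Delta-1}\log\log n+\log n\big),
\qquad \Delta=1/\log_2(2/\alpha),
\]
where $L(t)=\Theta(t^\Delta)$ is a deterministic convex function with
$L(2t/\alpha)=2L(t)$.
\begin{itemize}
\item Typical distances obey the same formula, without the term $\log n$.
\item Neither error term can be reduced.
\item The formula holds for long-range percolation in every dimension.
\end{itemize}
This answers two questions of Biskup and Krieger. Previously the diameter was
known only up to a factor $(\log n)^{o(1)}$, even with all nearest-neighbour
edges present.
\end{abstract}

\section{Introduction}

The \emph{percolation graph} $G_p$ of a graph $G$ retains each edge of $G$
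independently with probability $p$. Distances in $G_p$ describe the Reed--Frost
epidemic on $G$: the nodes infected in round $t$ are those at distance $t$ from
the source. The diameter of the giant component is therefore the longest time
that a large outbreak can last, over all choices of the source. We study this
quantity in the model of Becchetti et al.~\cite{BCPTZ}.

\begin{definition}[Power-law small-world graphs]
A graph sampled from $\mathcal{SW}(n,\alpha)$ consists of the cycle on
$\{0,\dots,n-1\}$, whose edges are the \emph{ring-edges}, and of independent
\emph{bridges}. Two nodes at ring-distance $k\ge2$ are joined by a bridge with
probability $k^{-\alpha}/Z_n$, where $Z_n=2\sum_{2\le j\le n/2}j^{-\alpha}$.
\end{definition}

Throughout, $G_p$ is the percolation graph of such a sample, so that ring-edges
and bridges may both be deleted. The central result of~\cite{BCPTZ} concerns
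$1<\alpha<2$. If $p$ is close enough to $1$, then $G_p$ has a connected subgraph
with $\Omega(n)$ nodes and diameter $O(\log^\eta n)$, where
$\eta=1/\log_2(\alpha(3-\alpha)/2)$. If $p<1/3$, all components have size
$O(\log n)$. This leaves open the intermediate values of $p$, the distances
among the remaining nodes of the giant component, and the true growth rate of
distances. We settle all three.

Section~\ref{sec:contribution} states the results and outlines the proofs, and
Section~\ref{sec:related} compares them with earlier work.
Section~\ref{sec:prelim} collects the tools. The main theorem is proved in
Section~\ref{sec:main}, and the tightness of its error terms in
Section~\ref{sec:tight}. Two standard arguments are left to the appendix.

\section{Our Contribution}\label{sec:contribution}

An event holds \emph{w.h.p.} if its probability is $1-n^{-\Omega(1)}$, and
\emph{a.a.s.} if its probability is $1-o(1)$. For $1<\alpha<2$ we set
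\[
\gamma=\frac\alpha2,\qquad \Delta=\frac1{\log_2(1/\gamma)}>1,\qquad
\xi(n)=(\log n)^{\Delta-1}\log\log n .
\]
Given a symmetric \emph{kernel} $J:\Z^d\setminus\{0\}\to[0,1]$, let $\G$ be the
graph on $\Z^d$ that contains each edge $\{x,y\}$ independently with probability
$J(x-y)$. For $\alpha>1$, the infinite counterpart of $G_p$ has $d=1$ and
\[
J_p(\pm1)=p,\qquad J_p(x)=p\,|x|^{-\alpha}/Z_\infty\quad(|x|\ge2).
\]
Let $p_c(\alpha)$ be the supremum of the $p$ for which this graph has no infinite
component. Counting paths gives $p_c(\alpha)\ge1/3$, and $p_c(\alpha)<1$ for
$\alpha<2$ by a theorem of Newman and Schulman~\cite{NS}.

\subsection*{Our results}

\begin{theorem}[Case $\alpha\in(1,2)$]\label{thm:sw}
Let $1<\alpha<2$ and $p_c(\alpha)<p\le1$, and let $\CC$ be the largest component
of $G_p$. There is a convex increasing function $L(t)=\Theta(t^\Delta)$ with
$L(t/\gamma)=2L(t)$, depending only on $\alpha$ and $p$, such that:
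\begin{enumerate}
\item For every $\varepsilon>0$, w.h.p.\ $|\CC|=\Omega(n)$ and
\[
(1-\varepsilon)L(\log n)\le\diam(\CC)\le L(\log n)+O(\xi(n)+\log n).
\]
\item A.a.s., all but $o(n^2)$ pairs of nodes of $\CC$ are at distance
$L(\log n)+O(\xi(n))$.
\end{enumerate}
In particular, $\diam(\CC)=L(\log n)+O(\xi(n)+\log n)$ a.a.s.
\end{theorem}

At $\alpha=3/2$, for instance, $\Delta\approx2.41$ whereas $\eta\approx5.88$.
Both error terms are needed.

\begin{theorem}[Tightness]\label{thm:tight}
Under the hypotheses of Theorem~\ref{thm:sw}, there is $c>0$ such that:
\begin{enumerate}
\item Along a sequence of values of $n$, a.a.s.\ all but $o(n^2)$ pairs of nodes
are at distance at least $L(\log n)+c\,\xi(n)$.
\item A.a.s., $\diam(\CC)\ge L(\log n)+c\log n-O(\xi(n))$.
\end{enumerate}
In particular, if $\alpha<\sqrt2$, then $\Delta<2$ and
$\diam(\CC)=L(\log n)+\Theta(\log n)$ a.a.s.
\end{theorem}

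Theorem~\ref{thm:sw} is a special case of a result in any dimension. We call $J$
a \emph{percolating kernel} if $J(x)=\Theta(|x|^{-\alpha d})$ as $|x|\to\infty$
for some $1<\alpha<2$, and either $J<1$ and $\G$ has an infinite component, or
$J=1$ on nearest neighbours. Let $\Lambda_n=\{0,\dots,n-1\}^d$. The
\emph{finite versions} of $\G$ are defined in Section~\ref{sec:prelim}. They
include the induced graph $\G[\Lambda_n]$ and, when $J=J_p$, the graph $G_p$.

\begin{theorem}[Any dimension]\label{thm:general}
For every percolating kernel there is a convex increasing function
$L(t)=\Theta(t^\Delta)$ with $L(t/\gamma)=2L(t)$ and the following properties.
Let $\CC$ be the largest component of a finite version $H_n$ of $\G$.
\begin{enumerate}
\item For every $\varepsilon>0$, w.h.p.\ $|\CC|=\Omega(n^d)$ and
\[
(1-\varepsilon)L(d\log n)\le\diam(\CC)\le L(d\log n)+O(\xi(n)+\log n).
\]
\item A.a.s., all but $o(n^{2d})$ pairs of nodes of $\CC$ are at distance
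$L(d\log n)+O(\xi(n))$.
\item Given that $0$ and $x$ lie in the infinite component of $\G$, their
distance is $L(d\log|x|)+O(\xi(|x|))$ with probability tending to $1$ as
$|x|\to\infty$.
\item The ball of radius $r$ around $0$ in $\G$ has expected size
$\exp(L^{-1}(r)+O(\log r))$.
\end{enumerate}
\end{theorem}

The threshold in Theorem~\ref{thm:sw} cannot be lowered. This follows from
classical results, which also cover the value $\alpha=2$, not treated
in~\cite{BCPTZ}.

\begin{proposition}\label{prop:sub}
If $\alpha>1$ and $p<p_c(\alpha)$, then w.h.p.\ all components of $G_p$ have size
$O(\log n)$. Moreover, $p_c(\alpha)=1$ for $\alpha\ge2$.
\end{proposition}

We do not treat $\alpha\le1$ or $p=p_c(\alpha)$. The function $L$ is defined by a
limit, and we have no closed formula for it. By~\cite[Theorem~1.2]{BK}, the
ratio $L(t)/t^\Delta$ is non-constant for some percolating kernels. We do not
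decide whether this is so for all of them.

\subsection*{Technical contribution: an overview}

Two sets of sizes $a$ and $a'$ in a region of volume $M$ tend to be adjacent when
$aa'$ exceeds $M^\alpha$. This suggests that the logarithm $g(r)$ of the expected
size of a ball satisfies
\begin{equation}\label{eq:recursion}
g(r)=\frac1\alpha\max_{k+l=r-1}\big(g(k)+g(l)\big)+O(\log r).
\end{equation}
The upper bound is a first-moment estimate. The lower bound is harder, because
the expectation might be dominated by rare, very large balls. We build a ball in
two ways: from two typical smaller balls, and from one typical ball and many
independent balls that together realize their expectation. The first
construction is efficient when typical and expected sizes are close. The second
is efficient when the upper bound is nearly attained at the smaller radius. A
weighted average of the two estimates shrinks the gap between the upper bound
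and the typical size by the factor $2/(\alpha+1)<1$ from one scale to the next.
This proves~\eqref{eq:recursion}, with no change in the edge probabilities.

For the diameter we must also control the worst node. We call a node \emph{rich}
if, at every scale, a ball of small radius around it fills a constant fraction
of its box. Balls around rich nodes grow at the optimal rate, with
superpolynomially small failure probability. It remains to show that a shortest
path cannot stay away from rich nodes for long. We sample the path every
$\Theta(K)$ steps, for a large constant $K$. Each sample contributes a factor
$\exp(O(K^{1/\Delta}))$ to a union bound, while keeping it away from rich nodes
has probability roughly $\exp(-K^{2-\alpha})$. Since $1/\Delta<2-\alpha$, the
distance to a rich node has an exponential tail.

\section{Related work}\label{sec:related}

\paragraph{Diameter.}
With all ring-edges present, Benjamini and Berger~\cite{BB} proved a
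polylogarithmic upper bound by a renormalization in the style of~\cite{NS}.
Biskup~\cite{B11} obtained $(\log n)^{\Delta+o(1)}$ in every dimension, again with
all nearest-neighbour edges present. Without those edges, upper bounds were
given by Crawford and Sly~\cite{CS} for the largest component of a box, and
in~\cite{BCPTZ} for a large subgraph of $G_p$.

\paragraph{Typical distances.}
Biskup~\cite{B04} identified the exponent $\Delta$ throughout the supercritical
phase, together with the binary structure of short paths. With
nearest-neighbour edges present, Biskup and Lin~\cite{BL} proved the order
$\Theta((\log|x|)^\Delta)$. For a continuum model they also found first-order
asymptotics, by taking limits along doubly exponential scales. The closest work
to ours is that of Biskup and Krieger~\cite{BK}. They proved first-order
asymptotics on $\Z^d$, with nearest-neighbour edges present and outside a
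countable set of edge intensities. In~\cite[Section~2.2, items (1) and (3)]{BK}
they ask for the extension to the percolation setting and for the scaling of
the diameter. Theorem~\ref{thm:general} gives both, with an error term and no
exceptional intensities. For the continuum model, \cite[Conjecture~1.5]{BL}
predicts a second term of order $(\log|x|)^{\Delta-1}$.
Lemma~\ref{lem:deficit} shows that on the lattice the second term is larger at
infinitely many scales.

\paragraph{Volume growth and component sizes.}
The upper bound in~\eqref{eq:recursion} adapts an argument of
Trapman~\cite{Tr}, which was refined in~\cite{B11,BL}. Hallatschek and
Fisher~\cite{HF} use a recursion of the same type as an approximation for
long-range dispersal. Our main external input is a theorem of Biskup~\cite{B04}
on large components in boxes, which builds on work of Berger~\cite{Be}. Much
finer results on component sizes are proved in~\cite{JKM,MK}; we do not need
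them.

\section{Model and Preliminaries}\label{sec:prelim}

Fix a percolating kernel $J$ and put $\nu=1/\Delta=1-\log_2\alpha$. By concavity
of the logarithm, $\nu<2-\alpha$, and we fix $\zeta\in(\nu,2-\alpha)$. The
positive constants $c,C$ depend only on the model and may change from line to
line. We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the
corresponding distance modulo $n$. The ball of radius $r$ around $x$ in a graph
$H$ is $B_H(x,r)$, and $B=B_\G$. Set
\[
g(r)=\log\E|B(0,r)|,\qquad
w(r)=\frac1\alpha\max_{k+l=r-1}\big(g(k)+g(l)\big)\quad(r\ge1).
\]
Counting paths gives $0\le g(r)\le Cr$.

\begin{definition}[Finite versions]
Random graphs $H_n$ on $\Lambda_n$ with independent edges are a \emph{finite
version} of $\G$ if, for all large $n$:
\begin{itemize}
\item[(H1)] the edge $\{x,y\}$ has probability between $J(x-y)$ and
$C\|x-y\|^{-\alpha d}$;
\item[(H2)] $\Pr(|B_{H_n}(x,r)|\ge2v)\le2\Pr(|B(0,r)|\ge v)$ for all $x$, all
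$v>0$ and all $r\le(\log n)^{2\Delta}$.
\end{itemize}
\end{definition}

By (H1) we may assume $\G[\Lambda_n]\subseteq H_n$, coupling the two graphs
independently on each pair of nodes. By (H2), $\E|B_{H_n}(x,r)|\le4e^{g(r)}$.
Clearly $\G[\Lambda_n]$ is a finite version. The next lemma, proved in
Appendix~\ref{app}, reduces Theorem~\ref{thm:sw} to Theorem~\ref{thm:general}.

\begin{lemma}\label{lem:version}
For $J=J_p$, the graph $G_p$ is a finite version of $\G$.
\end{lemma}

We use the BK inequality~\cite{vdBK} in the following form. The probability that
several given connections, each with a bound on its length, are realized by
edge-disjoint paths is at most the product of their probabilities. We also use
the following result, which is trivial if $J=1$ on nearest neighbours.

\begin{theorem}[{\cite[Theorem~3.2]{B04}}]\label{thm:biskup}
There is $\rho>0$ such that, for every large enough cube $Q$, the graph $\G[Q]$
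has a component with at least $\rho|Q|$ nodes with probability at least
$1-\exp(-|Q|^\zeta)$.
\end{theorem}

\paragraph{Cells.}
In $\Z^d$, the \emph{cells of level $i$} are the dyadic cubes of side $2^i$. In
$\Lambda_n$, for $i\le\log_2n$, they are products of the intervals
$[k2^i,(k+1)2^i)$, where an incomplete last interval is merged with its
predecessor. In both cases the partitions are nested, and a cell of level $i$
has between $U_i=2^{di}$ and $2^dU_i$ nodes. For real $N\ge1$, an
\emph{$N$-cell} (or \emph{$N$-cube}) is a cell (or dyadic cube) of the least level
$i$ with $U_i\ge N$. Define
\[
V(x,r,N)=|B_{\G[Q]}(x,r)|,\qquad\text{where $Q$ is the $N$-cell containing $x$.}
\]
This is nondecreasing in $r$ and in $N$. We write $V(r,N)$ for this variable in
$\Z^d$ when $x$ is uniform in an $N$-cube.

\begin{fact}\label{fact:edge}
Let $A,A'$ be disjoint subsets of an $M$-cell, or of two adjacent $M$-cells, with
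$|A||A'|\ge C$. The probability that no edge of $\G$ joins them is at most
$\exp(-c|A||A'|M^{-\alpha})$.
\end{fact}

Indeed, all but $O(\min\{|A|,|A'|\})$ of the pairs have probability at least
$cM^{-\alpha}$.

\paragraph{Growing a ball.}
Our constructions use the following step, which is valid in both $\Z^d$ and
$\Lambda_n$.

\begin{lemma}\label{lem:step}
There is $c_0\in(0,1]$ with the following property. Let $a\ge C$ and
$N_1,N_2\le2^{-d}M$, and put $u=M\,\E\min\{1,aV(l,N_2)M^{-\alpha}\}$. Then, for
every $x$ and $k$,
\[
\Pr\big(V(x,k+l+1,M)<c_0u\ \big|\ V(x,k,N_1)\ge a\big)\le e^{-cu/N_2}.
\]
\end{lemma}

\begin{proof}
Condition on the edges inside the $N_1$-cell of $x$, and let $A$ be the ball of
radius $k$ around $x$ in that cell. The rest of the $M$-cell of $x$ contains
disjoint $N_2$-cubes of total volume at least $2^{-d}M$. For each such cube $Q$,
let $Y_Q$ count the nodes $y\in Q$ for which an edge joins $A$ to
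$B_{\G[Q]}(y,l)$. These nodes are counted by $V(x,k+l+1,M)$. The $Y_Q$ are
independent and at most $2^dN_2$. By Fact~\ref{fact:edge}, $\sum_Q\E Y_Q\ge2c_0u$
for a suitable $c_0$. The Chernoff bound gives the claim.
\end{proof}

Since $V(l,N_2)\le2^dN_2$, the quantity $u\le M$ satisfies
\begin{align}
u&\ge M\,\Pr(V(l,N_2)\ge a') &&\text{if }M^\alpha\le aa',\label{eq:u1}\\
u&\ge2^{-d}M\,\E V(l,N_2)/N_2 &&\text{if }M^\alpha=aN_2.\label{eq:u2}
\end{align}
The next lemma is a form of the doubling argument of~\cite{NS,BB,B04}.

\begin{lemma}\label{lem:double}
For each $q\in(0,1]$ there is $C_q$ with the following property. Suppose that
$M_0\ge C_q$ and $\Pr(V(r,M_0)\ge qM_0)\ge q$. Put $\sigma_q=c_0q/2$ and
$M_{j+1}=(\sigma_qM_j)^{1/\gamma}$. Then, for all $j\ge0$,
\[
\Pr\big(V(2^j(r+1)-1,M_j)\ge\sigma_qM_j\big)\ge q/2
\quad\text{and}\quad \gamma^j\log M_j\ge\log M_0-C_q .
\]
\end{lemma}

\begin{proof}
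Call the probability $q_j$, so that $q_0\ge q$. If $q_j\ge q/2$, apply
Lemma~\ref{lem:step} and~\eqref{eq:u1} with $N_1=N_2=M_j$, $a=a'=\sigma_qM_j$ and
$M=M_{j+1}$. This gives $q_{j+1}\ge q_j-\exp(-cqM_{j+1}/M_j)$. For large $M_0$
these losses sum to at most $q/2$. The second claim follows from
$\gamma^{j+1}\log M_{j+1}=\gamma^j\log M_j+\gamma^j\log\sigma_q$.
\end{proof}

By Theorem~\ref{thm:biskup}, the hypothesis holds for every large $M_0$, with
$q=\rho/2$ and $r=\lceil2^dM_0\rceil$. Every large $N$ equals $M_j$ for some $M_0$
in a fixed bounded interval, and then $2^j=\gamma^{-j\Delta}\le C(\log N)^\Delta$.
Hence, with $\sigma=c_0\rho/4$ and $R(N)=\lceil C(\log N)^\Delta\rceil$,
\begin{equation}\label{eq:seed}
\Pr\big(V(R(N),N)\ge\sigma N\big)\ge\rho/4\qquad\text{for all large $N$.}
\end{equation}
In particular, $g(r)\ge cr^\nu$ for large $r$.

\section{The case $1<\alpha<2$}\label{sec:main}

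We derive Theorem~\ref{thm:general} from three lemmas. The first identifies the
function $L$.

\begin{lemma}\label{lem:volume}
There is a concave increasing function $F(x)=\Theta(x^\nu)$ on $[0,\infty)$, with
$F(2x)=F(x)/\gamma$, such that $g(r)$ and $w(r)$ both equal $F(r)+O(\log r)$.
\end{lemma}

The one-sided derivatives of such a function at $x$ lie between
$(F(2x)-F(x))/x$ and $F(x)/x$, so they are $\Theta(x^{\nu-1})$. We define
$L=F^{-1}$. Then $L$ is convex, $L(t/\gamma)=2L(t)$, and
\begin{equation}\label{eq:slope}
|L(t+z)-L(t)|=\Theta(|z|\,t^{\Delta-1})\qquad\text{for }|z|\le t/2 .
\end{equation}

Let $i_0$ be a large constant and put $K=2^dU_{i_0}$. Define $t_{i_0}=K$ and
$t_i=t_{i-1}+R(U_i)+1$ for $i>i_0$, so that $t_i\le K+Ci^{\Delta+1}$. A node
$x\in\Lambda_n$ is \emph{$i$-rich} if $V(x,t_i,U_i)\ge\sigma U_i$. It is
\emph{rich} if it is $i$-rich for all $i_0\le i\le\log_2n$.

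\begin{lemma}\label{lem:delay}
If $i_0$ is large enough, the following holds for all large $n$, all
$x\in\Lambda_n$ and all integers $s\ge2$. The probability that $H_n$ has a node at
distance exactly $5Ks$ from $x$, but no rich node within distance $6Ks$ of $x$,
is at most $e^{-s}$.
\end{lemma}

\begin{lemma}\label{lem:rich}
W.h.p., any two rich nodes are within distance $L(d\log n)+O(\xi(n))$ in
$\G[\Lambda_n]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Claim 4 is part of Lemma~\ref{lem:volume}. By Theorem~\ref{thm:biskup},
$|\CC|\ge\rho n^d$ w.h.p.

Let $0\le z\le\frac12\log n$ and $r=\lfloor L(d\log n-C\log\log n-z)\rfloor$. By
Lemma~\ref{lem:volume}, the expected number of ordered pairs within distance $r$
in $H_n$ is at most $4n^de^{g(r)}\le n^{2d}e^{-z}$. We apply Markov's inequality
and~\eqref{eq:slope}. Taking $z=\log\log n$ gives the lower bound in Claim 2.
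Taking $z$ to be a small multiple of $\log n$ shows that, w.h.p., every component
with at least $\rho n^d$ nodes has diameter at least $(1-\varepsilon)L(d\log n)$.

Now take $s=\lceil(d+1)\log n\rceil$ in Lemma~\ref{lem:delay}. In a component of
diameter at least $10Ks$, every node has some node at distance $5Ks$. By a union
bound, w.h.p.\ all nodes of such components are within distance $6Ks$ of rich
nodes. Since $\Delta>1$, this applies to every component with at least $\rho n^d$
nodes. Lemma~\ref{lem:rich} now gives the upper bound in Claim 1. It also shows
that
\begin{equation}\label{eq:unique}
\text{w.h.p., $\CC$ is the only component with at least $\rho n^d$ nodes.}
\end{equation}
With $s=\lceil\log\log n\rceil$ instead, a.a.s.\ all but $o(n^d)$ nodes of $\CC$ are
within distance $O(\log\log n)$ of a rich node. This completes Claim 2.

For Claim 3, a path from $0$ to $x$ with at most $r$ edges has an edge of length
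at least $|x|/r$. By the BK inequality, such a path exists with probability at
most $Cr(r/|x|)^{\alpha d}e^{\alpha w(r)}$. This tends to $0$ for
$r=\lfloor L(d\log|x|-C\log\log|x|)\rfloor$. For the upper bound, take a box of
side $4|x|$ centred at the origin, and let $s\to\infty$ slowly. With probability
$1-o(1)$ the box contains $B(0,5Ks)$ and $B(x,5Ks)$. If $0$ and $x$ lie in the
infinite component, each then has a node at distance $5Ks$ in the box. Apply
Lemmas~\ref{lem:delay} and~\ref{lem:rich} to the box. The conditioning is
harmless, since its probability is bounded below by Harris' inequality.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:volume}}

We first bound the size of a ball, and the region that it occupies.

\begin{lemma}\label{lem:long}
For $r\ge1$ we have $g(r)\le w(r)+C\log(r+1)$. Moreover, if $v>0$ and
$N\ge(r+1)^C(e^{\alpha w(r)}/v)^{1/(\alpha-1)}$, then at least half of the nodes
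$x$ of an $N$-cube satisfy $\E\big[|B(x,r)|-V(x,r,N)\big]\le v/2$.
\end{lemma}

\begin{proof}
Consider the nodes joined to $x$ by a self-avoiding path with at most $r$ edges,
one of them longer than $\lambda$. By the BK inequality, their expected number is
at most
\[
\sum_{k+l=r-1}e^{g(k)+g(l)}\sum_{|z|>\lambda}J(z)
\le Cr\,\lambda^{-d(\alpha-1)}e^{\alpha w(r)}.
\]
All other nodes of $B(x,r)$ are reached inside $x+[-r\lambda,r\lambda]^d$. Taking
$\lambda^d=e^{w(r)}$ gives the first claim. For the second, choose $\lambda$ so
that the displayed bound equals $v/2$. The $N$-cube has side at least
$4dr\lambda$, so it contains $x+[-r\lambda,r\lambda]^d$ for at least half of its
nodes $x$.
\end{proof}

Take $v=e^{g(l)}$ and put $W(l)=(l+1)^C\exp\big(\frac{\alpha w(l)-g(l)}{\alpha-1}\big)$.
Then $\E V(l,W(l))\ge e^{g(l)}/4$. By~\eqref{eq:u2}, if Lemma~\ref{lem:step} is
used with $N_2=W(l)$ and $M=(aW(l))^{1/\alpha}$, then
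\begin{equation}\label{eq:u3}
\log u\ge\frac{\log a+g(l)}{\alpha}-\big(w(l)-g(l)\big)-C\log(l+1).
\end{equation}

\paragraph{The function $F$.}
Let $h$ be the least concave majorant of $g$ on $[0,\infty)$. It is finite and
nondecreasing, and $w(r)\le h(r/2)/\gamma$. By Lemma~\ref{lem:long}, the concave
function $h(x/2)/\gamma+C\log(x+1)$ majorizes $g$. Therefore
\[
h(x)\le h(x/2)/\gamma+C\log(x+1)\qquad(x\ge0).
\]
So the nonnegative sequence $\gamma^jh(2^jx)$ is nonincreasing up to summable
errors. It converges, and its limit satisfies
\begin{equation}\label{eq:F}
F(x):=\lim_{j\to\infty}\gamma^jh(2^jx)\le h(x)+C\log(x+2).
\end{equation}
The function $F$ is concave and nondecreasing, and $F(2x)=F(x)/\gamma$. Since
$g(r)\ge cr^\nu$, we have $F(x)=\Theta(x^\nu)$, and so the derivatives of $F$ are
$\Theta(x^{\nu-1})$. By monotonicity, the convergence in~\eqref{eq:F} is uniform
on $[1,2]$. Hence
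\[
\Err(r):=\log(r+2)+\sup_{x\le r}|h(x)-F(x)|=o(F(r)).
\]
We will show that $\Err(r)=O(\log r)$. The next lemma gives growth at rate $F$,
with an error controlled by $\Err$. It holds in $\Z^d$, and in $\Lambda_n$ whenever
the cells involved are defined.

\begin{lemma}\label{lem:chain}
Put $m(r)=e^{F(r)-C_1\Err(r)}$ and $M(r)=e^{F(r)+C_1\Err(r)}$, for a large enough
constant $C_1$. For all large $r_*$ and all integers $r\ge r_*$, there is
$r_0\in[r_*/5,r_*]$ such that, for every $x$ and $t$,
\[
\Pr\big(V(x,t,M(r_0))\ge\sigma M(r_0),\ \ V(x,t+r+C\log r,M(r))<m(r)\big)
\le\exp\big(-e^{cr_*^\nu}\big).
\]
\end{lemma}

\begin{proof}
Call an integer $b$ a \emph{contact point} if $h(b)=g(b)$. As $h$ is unbounded and
sublinear, there are infinitely many contact points, and $h$ is affine between
consecutive ones. Since
\[
\frac{h(4b)-h(2b)}{h(2b)-h(b)}\to\frac1\gamma<2\qquad(b\to\infty),
\]
large consecutive contact points $b<b'$ satisfy $b'<4b$.

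Given a large $r$, choose consecutive contact points with $b\le r/2\le b'$. Let $l$
be the one nearer to $r/2$, and let $k=r-l\in[b,b']$. Then
\[
k,l\in[r/5,4r/5],\qquad g(l)=h(l),\qquad h(k)+h(l)=2h(r/2).
\]
It follows that $F(k)+F(l)=\alpha F(r)+O(\Err(r))$. Also
$g(l)-C\log(l+1)\le w(l)\le h(l/2)/\gamma$, so each of $g(l)$, $w(l)$ and
$\log W(l)$ equals $F(l)+O(\Err(r))$.

We use Lemma~\ref{lem:step} with $N_1=M(k)$, $a=m(k)$, $N_2=W(l)$ and
$M=(aW(l))^{1/\alpha}$. By~\eqref{eq:u3}, there is $C$ independent of $C_1$ with
\[
\log M\le F(r)+C\Err(r),\qquad \log(c_0u)\ge F(r)-(C_1/\alpha+C)\Err(r).
\]
Choose $C_1\ge C_1/\alpha+C$, so that $M\le M(r)$ and $c_0u\ge m(r)$. Both $\log M$
and $\log u$ equal $(1+o(1))F(r)$, whereas $\log N_1$ and $\log N_2$ are at most
$(1+o(1))F(4r/5)\le(1-c)F(r)$. So Lemma~\ref{lem:step} applies, and for every $t$,
\[
\Pr\big(V(x,t,M(k))\ge m(k),\ \ V(x,t+r-k+1,M(r))<m(r)\big)\le\exp(-e^{cr^\nu}).
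\]
Repeat the passage from $r$ to $k$ until the first value $r_0\le r_*$. This takes
$O(\log r)$ steps. Sum the failure probabilities, and note that
$\sigma M(r_0)\ge m(r_0)$.
\end{proof}

Take $r_*$ to be a large constant, start from~\eqref{eq:seed}, and apply the lemma
with $r-\lceil C\log r\rceil$ in place of $r$. We obtain, for all large $r$,
\begin{equation}\label{eq:typical}
\Pr\big(V(r,M(r))\ge e^{F(r)-C\Err(r)}\big)\ge\rho/8 .
\end{equation}
Together with $g\le h$ and $g(r)-C\log(r+1)\le w(r)\le h(r/2)/\gamma$, this gives
\begin{equation}\label{eq:gw}
g(r)=F(r)+O(\Err(r)),\qquad w(r)=F(r)+O(\Err(r)).
\end{equation}
We now prove the lower bound in~\eqref{eq:recursion}.

\begin{lemma}\label{lem:contract}
For $r\ge1$ we have $g(r)\ge w(r)-C\log(r+1)$.
\end{lemma}

\begin{proof}
Let $r$ be large, and let $k+l=r-1$ attain the maximum defining $w(r)$.
By~\eqref{eq:gw}, both $g(k)$ and $g(l)$ are at least
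$\alpha w(r)-g(r)=(\alpha-1+o(1))F(r)$. Hence there are constants
$\kappa,\epsilon>0$ such that
\[
\kappa r\le k,l\le(1-\kappa)r,\qquad F(k),F(l)\le(1-2\epsilon)F(r).
\]
Choose $\beta$ with $(1-\kappa)^\beta\le1/2$, and put
$\bar N(r)=e^{(1+\epsilon)F(r)}$. Let $f(r)$ be the largest number with
\[
\Pr\big(V(r,\bar N(r))\ge e^{f(r)}\big)\ge r^{-\beta}.
\]
Markov's inequality gives $f(r)\le g(r)+\beta\log r$. With~\eqref{eq:typical}, this
shows that $f(r)=(1+o(1))F(r)$. Define the two gaps
\[
\delta=g-f,\qquad \Gamma=w-f,
\]
and name $k$ and $l$ so that $\delta(k)\le\delta(l)$.

We apply Lemma~\ref{lem:step} twice, both times with $N_1=\bar N(k)$ and
$a=e^{f(k)}$. The first time we take $N_2=\bar N(l)$, $a'=e^{f(l)}$ and
$M=(aa')^{1/\alpha}$, and use~\eqref{eq:u1}. The second time we take $N_2=W(l)$ and
$M=(aW(l))^{1/\alpha}$, and use~\eqref{eq:u3}. In both cases $\log M$ and $\log u$
equal $(1+o(1))F(r)$, while $\log N_1,\log N_2\le(1-\epsilon)F(r)$. So the lemma
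applies, $M\le\bar N(r)$, and
\[
\Pr\big(V(r,\bar N(r))\ge c_0u\big)\ge k^{-\beta}/2\ge r^{-\beta}.
\]
Thus $f(r)\ge\log(c_0u)$, and the two applications give
\begin{align*}
f(r)&\ge\big(f(k)+f(l)\big)/\alpha-C\log r,\\
f(r)&\ge\big(f(k)+g(l)\big)/\alpha-\big(\Gamma(l)-\delta(l)\big)-C\log r.
\end{align*}
Subtract these from $w(r)=(g(k)+g(l))/\alpha$ and use $\delta(k)\le\delta(l)$:
\[
\Gamma(r)\le\frac2\alpha\,\delta(l)+C\log r,\qquad
\Gamma(r)\le\Gamma(l)-\frac{\alpha-1}\alpha\,\delta(l)+C\log r .
\]
Averaging with weights $\frac{\alpha-1}{\alpha+1}$ and $\frac2{\alpha+1}$ eliminates
$\delta(l)$ and leaves
\[
\Gamma(r)\le\frac2{\alpha+1}\,\Gamma(l)+C\log r .
\]
Since $l<r$ and $\frac2{\alpha+1}<1$, induction gives $\Gamma(r)\le C'\log(r+1)$.
Finally, $g(r)\ge f(r)-\beta\log r=w(r)-\Gamma(r)-\beta\log r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:volume}]
Lemma~\ref{lem:contract} gives $g(2k+1)\ge g(k)/\gamma-C\log(k+2)$ for all $k\ge0$.
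Iterating,
\[
\gamma^jh\big(2^j(k+1)\big)\ge\gamma^jg\big(2^j(k+1)-1\big)\ge g(k)-C\log(k+2).
\]
Let $j\to\infty$ and use $F(k+1)\le F(k)+F(1)$. This shows that the concave function
$F(x)+C\log(x+2)$ majorizes $g$, and hence $h$. With~\eqref{eq:F} we get
$\Err(r)=O(\log r)$, and~\eqref{eq:gw} completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:delay}}

In this proof, $D$ is the distance in $H_n$, and the constants $c,C$ do not depend
on $i_0$. Terms $o(1)$ tend to $0$ as $i_0\to\infty$, uniformly in $s$ and $n$.

\paragraph{Bad cells.}
A cell of level $i_0$ is \emph{bad} if fewer than $\rho U_{i_0}$ of its nodes are
$i_0$-rich. A cell of level $i>i_0$ is \emph{bad} if one of its nodes is
$(i-1)$-rich but not $i$-rich. These events depend only on the edges inside the
cell. We claim that
\begin{equation}\label{eq:bad}
\Pr(\text{a given cell of level $i$ is bad})\le\exp(-U_i^\zeta)\qquad(i\ge i_0).
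\end{equation}
For $i=i_0$ this follows from Theorem~\ref{thm:biskup}, since the cell has at most
$K$ nodes and $\sigma\le\rho$. For $i>i_0$, fix $\zeta'\in(\zeta,2-\alpha)$ and apply
Lemma~\ref{lem:step} with
\[
k=t_{i-1},\quad N_1=U_{i-1},\quad a=\sigma N_1,\quad l=R(U_i),\quad
N_2=U_i^{1-\zeta'},\quad M=U_i .
\]
With $a'=\sigma N_2$ we have $aa'\ge M^\alpha$. So~\eqref{eq:u1} and~\eqref{eq:seed}
give $c_0u\ge\sigma U_i$. Each node thus fails with probability at most
$\exp(-cU_i^{\zeta'})$, and a union bound proves~\eqref{eq:bad}.

\paragraph{Stuck sequences.}
Call a node \emph{remote} if no $i_0$-rich node is within distance $K$ of it. A
sequence $y_1,\dots,y_s$ is \emph{stuck} if no $y_j$ is rich, every $y_j$ is either
$i_0$-rich or remote, and $3K|j-j'|\le D(y_j,y_{j'})<\infty$ for all $j,j'$. We show
that, for every fixed sequence,
\begin{equation}\label{eq:stuck}
\Pr(y_1,\dots,y_s\text{ is stuck})\le\exp\big(-sK^{\zeta-o(1)}\big).
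\end{equation}

\emph{Case 1: at least $s/2$ of the $y_j$ are $i_0$-rich.} For each such $j$, let
$i$ be the first level at which $y_j$ is not $i$-rich. Charge $j$ to the cell of
level $i$ containing $y_j$, which is bad. This cell contains $\sigma U_{i-1}$ nodes
within distance $t_{i-1}$ of $y_j$, and these sets are disjoint for indices more
than $t_i/K$ apart. So a cell of level $i$ is charged at most
$C(1+t_i/K)\le Ci^{\Delta+1}$ times. Some level $i>i_0$ receives at least $s/(2i^2)$
charges. At that level, at least $cs/i^{\Delta+3}$ of the cells containing
$y_1,\dots,y_s$ are bad. Cells of one level are independent, so
by~\eqref{eq:bad} this case has probability at most
\[
\sum_{i>i_0}2^s\exp\big(-csU_i^\zeta/i^{\Delta+3}\big)\le\exp\big(-sK^{\zeta-o(1)}\big).
\]

\emph{Case 2: at least $s/2$ of the $y_j$ are remote.} Fix the set $S$ of remote
indices, in at most $2^s$ ways. To each cell $Q$ of level $i_0$ assign a cell $Q^+$
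of that level sharing a face with it. For each $j\in S$ in turn, run a
breadth-first search in $H_n$ from $y_j$ until it has processed $K$ nodes. A node
$v\in Q$ is processed as follows.
\begin{enumerate}
\item Inspect $Q$ and $Q^+$, that is, reveal all pairs inside each of them in both
$\G$ and $H_n$. Abort if $v$ is $i_0$-rich or was processed by an earlier search.
\item Reveal all pairs containing $v$. Abort if $v$ is adjacent to an $i_0$-rich
node of $Q^+$.
\end{enumerate}
Abort also if a search runs out of nodes. On the event under consideration the
procedure does not abort. Indeed, each $y_j$ lies in a component with more than $K$
nodes, and each search processes only nodes within distance $K-1$ of its root.

Every revealed pair lies inside an inspected cell or contains a processed node.
Processed nodes lie in inspected cells and are not $i_0$-rich. This has two
consequences. First, a newly inspected cell is independent of the past, so it
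obeys~\eqref{eq:bad} conditionally. Second, the pairs between $v$ and the
$i_0$-rich nodes of $Q^+$ are unrevealed before step 2. If $Q^+$ is not bad,
Fact~\ref{fact:edge} shows that step 2 is survived with conditional probability
at most $\exp(-cK^{1-\alpha})$.

A complete run processes $K|S|$ distinct nodes. The probability of surviving
$K|S|/2$ steps in which $Q^+$ is not bad is at most $\exp(-cK^{2-\alpha}|S|)$.
Otherwise $Q^+$ is bad for at least $K|S|/2$ nodes. A cell serves as $Q^+$ for at
most $2dK$ nodes, so at least $|S|/(4d)$ of the at most $2K|S|$ inspected cells are
bad. This has probability at most $\big(CK\exp(-U_{i_0}^\zeta)\big)^{|S|/(4d)}$.
Summing over $S$ completes the proof of~\eqref{eq:stuck}.

\paragraph{Counting paths.}
Suppose that the event of the lemma occurs. Take a shortest path of length $5Ks$
starting at $x$, and let $x_j$ be its node at distance $5Kj$, for $1\le j\le s$. If
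$x_j$ is remote, put $y_j=x_j$. Otherwise let $y_j$ be an $i_0$-rich node within
distance $K$ of $x_j$. The sequence $y_1,\dots,y_s$ is stuck.

Follow a shortest path from $y_j$ to $x_j$ until it first meets the original path,
at a node $z_j$, and put $z_0=x$. The $2s$ connections from $z_{j-1}$ to $z_j$ and
from $z_j$ to $y_j$ are realized by edge-disjoint paths of length at most $7K$. For
fixed $(y_j,z_j)_j$, the BK inequality bounds the probability of this by
\[
\prod_{j=1}^s\tau(z_{j-1},z_j)\,\tau(z_j,y_j),\qquad\text{where }
\tau(y,z)=\Pr(D(y,z)\le7K).
\]
A path of at most $7K$ edges from $y$ to $z\ne y$ has an edge of $\|\cdot\|$-length
at least $\|y-z\|/(7K)$. So (H1), (H2) and the BK inequality give
$\tau(y,z)\le C(K/\|y-z\|)^{\alpha d}e^{2g(7K)}$. Fix $\theta\in(1/\alpha,1)$. Since
$\theta\alpha d>d$, we get $\sum_z\tau(y,z)^\theta\le e^{CK^\nu}$.

Now use $\Pr(A\cap A')\le\Pr(A)^\theta\Pr(A')^{1-\theta}$ and~\eqref{eq:stuck}, and
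sum over all $(y_j,z_j)_j$. The event of the lemma has probability at most
\[
\exp\big(2CsK^\nu-(1-\theta)sK^{\zeta-o(1)}\big).
\]
Since $\nu<\zeta$, this is at most $e^{-s}$ when $i_0$ is large.\qed

\subsection{Proof of Lemma~\ref{lem:rich}}

Put $\omega=\log\log n$, and let $i_1$ be the least level with
$\log U_{i_1}\ge\omega^3$. All failure probabilities below are smaller than any
power of $1/n$, so we may take union bounds over nodes, pairs and levels.

For $i_1<i\le\log_2n$, let $r_i=\lceil L(\gamma\log U_i+C_2\omega)\rceil$. We know
that $\Err(r_i)=O(\omega)$. So, for a large constant $C_2$ and all large $n$,
\[
m(r_i)\ge U_i^\gamma\log n,\qquad M(r_i)\le U_i^\gamma(\log n)^C\le U_{i-1}.
\]
Apply Lemma~\ref{lem:chain} with $r=r_i$, $r_*=\omega^{2\Delta}\le r_i$ and
$t=t_{i_1}\le\omega^C$. Since $\log M(r_0)=\Theta(\omega^2)$, the $M(r_0)$-cells have
level between $i_0$ and $i_1$. Thus every rich node $x$ has
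$V(x,t,M(r_0))\ge\sigma M(r_0)$. The failure probability is
$\exp(-e^{c\omega^2})$. Hence, w.h.p., for every rich $x$ and every such $i$,
\begin{equation}\label{eq:large}
V(x,r_i+\omega^C,U_{i-1})\ge U_i^\gamma\log n .
\end{equation}

Let $x,y$ lie in the same cell of level $i>i_1$ but in different cells of level
$i-1$. Condition on the edges inside those two cells. If both balls
satisfy~\eqref{eq:large}, then by Fact~\ref{fact:edge} they are adjacent except
with probability $\exp(-c\log^2n)$. So, w.h.p., all such rich pairs are within
distance
\[
2r_i+2\omega^C+1\le L(d\log n+C_2\omega/\gamma)+O(\omega^C)=L(d\log n)+O(\xi(n)).
\]

The top level has a single cell, so it remains to treat rich nodes $x,y$ in the same
cell of level $i_1$. Put $U=U_{i_1}$. An adjacent cell contains $cU^{1-\gamma}$
disjoint $U^\gamma$-cubes. By~\eqref{eq:seed}, except with probability
$\exp(-cU^{1-\gamma})$, one of them contains a ball of radius $R(U)$ with at least
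$\sigma U^\gamma$ nodes. The balls of radius $t_{i_1}$ around $x$ and $y$ in their own
cell have at least $\sigma U$ nodes. By Fact~\ref{fact:edge}, each is adjacent to
that ball except with probability $\exp(-cU^{1-\gamma})$. Then $x$ and $y$ are
within distance $\omega^C$.\qed

\section{Tightness of the error terms}\label{sec:tight}

The first claim of Theorem~\ref{thm:tight} rests on the following lemma, which
holds for every percolating kernel.

\begin{lemma}\label{lem:deficit}
Let $v(t)=e^tt^{-1/5}$. Then
$\liminf_{r\to\infty}\Pr\big(|B(0,r)|\ge v(F(r))\big)=0$.
\end{lemma}

\begin{proof}
The idea is that there are many nearly optimal ways to divide the length of a path
between the two sides of its longest edge. If balls were as large as $v(F(r))$,
using all these ways at once would give growth faster than $F$.

Suppose that the probability is at least $q>0$ for all large $r$. Constants below
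may depend on $q$. Apply Lemma~\ref{lem:long} with $r=\lceil L(t)\rceil$ and
$v=qv(t)/2$. By Lemma~\ref{lem:volume} and Markov's inequality, for all large
real $t$,
\begin{equation}\label{eq:assume}
\Pr\big(V(\lceil L(t)\rceil,e^tt^C)\ge v(t)/2\big)\ge q/4 .
\end{equation}
Being convex, $L$ has a second-order Taylor expansion at some $t_0>0$. Let
$t=t_0\gamma^{-i}$ with $i$ large. Since $L(t+z)=2^iL(t_0+t_0z/t)$ and
$2^i=\Theta(t^\Delta)$,
\begin{equation}\label{eq:second}
L(t+z)+L(t-z)\le2L(t)+Ct^{\Delta-1}\qquad\text{for }|z|\le2\sqrt t .
\end{equation}

Define $M$ by $M^\alpha=\sqrt t\,v(t)^2$, and put $N=e^{t+3\sqrt t}=o(M)$. Choose $x$
and $y$ independently and uniformly in an $M$-cube. With probability $1-o(1)$ they
lie in different $N$-cubes, and we condition on these two cubes. For
$1\le j\le\sqrt t$, let $A_j$ be the ball of radius $\lceil L(t+2j)\rceil$ around $x$
in its cube. Let $A'_j$ be the ball of radius $\lceil L(t-2j)\rceil$ around $y$ in its
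cube. Call $j$ \emph{good} if $|A_j|\ge v(t+2j)/2$ and $|A'_j|\ge v(t-2j)/2$.
By~\eqref{eq:assume}, each $j$ is good with probability at least $q^2/16$. So, with
probability at least $c$, there are at least $c\sqrt t$ good indices.

The numbers $v(t+2j)$ at least double with $j$. We can therefore choose, in
increasing order of the good indices, disjoint sets $\tilde A_j\subseteq A_j$ of size
$\lfloor v(t+2j)/4\rfloor$. The sets $\tilde A_j\times A'_j$ are disjoint and contain
at least $c\sqrt t\,v(t)^2=cM^\alpha$ pairs in total. By Fact~\ref{fact:edge}, one of
these pairs is an edge with probability at least $c$. By~\eqref{eq:second}, $x$ and
$y$ are then within distance $r=\lceil2L(t)+Ct^{\Delta-1}\rceil$ inside the $M$-cube.

Thus $\E V(r,M)\ge cM$, and so $\Pr(V(r,M)\ge q'M)\ge q'$ for some $q'>0$ independent
of $t$. Lemma~\ref{lem:double} and the definition of $F$ give
\[
F(r+1)\ge\log M-C=\frac t\gamma+\frac{\log t}{10\alpha}-C .
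\]
But $r+1=L(t/\gamma)+O(t^{\Delta-1})$, so $F(r+1)\le t/\gamma+C$ by~\eqref{eq:slope}.
This is a contradiction for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
For Claim 1, let $r\to\infty$ along a sequence on which the probability in
Lemma~\ref{lem:deficit} tends to $0$. Put $n=\lceil e^{F(r)}F(r)^{-1/10}\rceil$. By
(H2), $\E|B_{G_p}(x,r)|\le2v(F(r))+o(n)=o(n)$. So a.a.s.\ only $o(n^2)$ pairs are
within distance $r$. Since $F(r)=\log n+\frac1{10}\log\log n+o(1)$, we have
$r\ge L(\log n)+c\,\xi(n)$ by~\eqref{eq:slope}.

For Claim 2, consider the cells of a level $i$ with
$2^i=\Theta((\log n)^{2/\zeta})$. By Theorem~\ref{thm:biskup} and
Fact~\ref{fact:edge}, w.h.p.\ the largest component of each cell fills a fraction at
least $\rho$ of it, and those of consecutive cells are adjacent.
By~\eqref{eq:unique}, they all lie in $\CC$.

Let $k=\lfloor c\log n\rfloor$, and take $\lfloor\sqrt n\rfloor$ evenly spaced arcs of
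$2k+1$ nodes. An arc is \emph{bare} if its ring-edges are present and its inner
nodes have no bridges. The probability $\pi$ of this is at least
$p^{2k}e^{-4k}\ge n^{-1/4}$, if $c$ is small. Assign to each arc a nearest cell
disjoint from it. A bare arc is \emph{attached} if its right end is adjacent to the
largest component of that cell. By Theorem~\ref{thm:biskup} and
Fact~\ref{fact:edge}, a bare arc is attached with conditional probability at least
$(\log n)^{-C_3}$.

For two different arcs, the only pairs on which both events depend are those
between their inner nodes. Both events require these pairs to be absent, which has
probability $1-o(1)$. So the probability that both arcs are attached is $1+o(1)$
times the product of the two probabilities. By Chebyshev's inequality, a.a.s.\ at
least $\frac13\sqrt n\,\pi(\log n)^{-C_3}$ arcs are attached.

By Lemma~\ref{lem:volume}, there is $r=L(\log n)-O(\xi(n))$ with
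$e^{g(r)}\le n(\log n)^{-C_3-1}$. Consider the ball of radius $k+r$ around the
midpoint of a bare arc. It is covered by the arc and by the balls of radius $r$
around its two ends, taken in the graph without the inner nodes. That graph is
independent of the arc being bare. So the ball has conditional expected size at
most $2k+1+8e^{g(r)}$. The expected number of bare arcs for which it has at least
$\rho n$ nodes is therefore $O(\sqrt n\,\pi(\log n)^{-C_3-1})$. Hence, a.a.s., the
midpoint of some attached arc lies in $\CC$ and has fewer than $\rho n\le|\CC|$ nodes
within distance $k+r$. This gives $\diam(\CC)>k+r$.
\end{proof}

\appendix
\section{Omitted proofs}\label{app}

Both proofs use the lifting argument of Benjamini and Schramm~\cite{BS}. Let $G'_p$
be the graph on $\{0,\dots,n-1\}$ with independent edges of probability
$J_p(\|x-y\|)$.

\begin{fact}\label{fact:lift}
For every $r\le\infty$, the size of $B_{G'_p}(x,r)$ is stochastically dominated by
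the size of $B(0,r)$ for the kernel $J_p$.
\end{fact}

\begin{proof}
Run a breadth-first search in $G'_p$ from $x$. Give each discovered node $y$ a lift
$\tilde y\in\Z$ congruent to it modulo $n$, starting with $\tilde x=x$. To test the
pair formed by $y$ and an undiscovered node $z$, read the edge of $\G$ between
$\tilde y$ and a nearest integer congruent to $z$. If it is present, that integer is
the lift of $z$. No pair is tested twice, and distinct pairs read distinct edges, so
the search has the correct law. Its tree lifts injectively into $\G$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:version}}

Condition (H1) holds because $Z_n\uparrow Z_\infty$, $\|x-y\|\le|x-y|$, and $J_p(x)$ is
nonincreasing in $|x|$. For (H2), obtain $G'_p$ from $G_p$ by keeping each bridge with
probability $Z_n/Z_\infty=1-O(n^{1-\alpha})$. Given $G_p$, each node of $B_{G_p}(x,r)$
leaves the ball with probability $O(rn^{1-\alpha})\le1/4$. So at least half of the ball
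remains with probability at least $1/2$. Now apply Fact~\ref{fact:lift}.\qed

\subsection{Proof of Proposition~\ref{prop:sub}}

Consider edge probabilities $1-e^{-b\Phi(x-y)}$ on $\Z$, with $\Phi\ge0$ symmetric and
summable. If $b$ is below its critical value, the size of the component of $0$ has
finite mean~\cite{AB}, and hence an exponential tail~\cite{AN84}.

Choose $p<p'<p''<p_c(\alpha)$ and define $\Phi$ by $J_{p''}=1-e^{-\Phi}$. The critical
value of $b$ is then at least $1$. By concavity, $J_{p'}\le1-e^{-(p'/p'')\Phi}$, so
component sizes for $J_{p'}$ have an exponential tail. For large $n$, the graph $G_p$
is stochastically dominated by $G'_{p'}$. Fact~\ref{fact:lift} and a union bound over
the nodes give the first claim.

By~\cite{AN86}, a kernel $J<1$ on $\Z$ with $\limsup_{x\to\infty}x^2J(x)\le1$ produces
no infinite component. For $J_p$ this limit is $0$ if $\alpha>2$, and it is
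$p/(\pi^2/3-2)<1$ if $\alpha=2$. Hence $p_c(\alpha)=1$ for $\alpha\ge2$.\qed

\end{document}
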